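# Macroscopic loops on the torus at Nienhuis' critical point for 0 < n < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nienhuis predicted that the loop $O(n)$ model on the hexagonal lattice has macroscopic loops at $x_c(n)=(2+\sqrt{2-n})^{-1/2}$ for all $0<n\le2$. This was known for $n\ge1$. We prove it for $0<n<1$ under periodic boundary conditions. On every torus, of any size and shape, the number of non-contractible loops is odd with probability between $n/(n+\sqrt{2-n})$ and $1/2$. The proof combines winding-phase cancellations with a sign theorem for graphs on the torus. It uses no correlation inequality.

## 1. Introduction

### The problem

Let $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$ be the triangular lattice and $\mathbb H$ its dual hexagonal lattice. A *torus* is a quotient $G=\mathbb H/\Lambda$, where $\Lambda\subset\mathbb T$ is a subgroup of finite index. We write $G_{L,M}$ when $\Lambda$ is generated by $L$ and $Me^{i\pi/3}$.

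A loop configuration $\omega$ is a set of vertex-disjoint cycles of $G$. Let $|\omega|$ be its number of edges, $\ell(\omega)$ its number of contractible loops, and $K(\omega)$ its number of non-contractible loops. The loop $O(n)$ measure is
$$\mathbb P_{G,n,x}(\omega)\propto x^{|\omega|}n^{\ell(\omega)+K(\omega)}.$$
Put
$$r=\sqrt{2-n},\qquad x_c(n)=(2+r)^{-1/2},\qquad \tilde x_c(n)=(2-r)^{-1/2}.$$

For $0<n\le 2$, the prediction of Nienhuis [N1], as formulated in [DGPS], is that loop lengths have exponential tails for $x<x_c(n)$ and that loops are macroscopic for $x\ge x_c(n)$. The point $x_c(n)$ should be a "dilute" critical point, distinct from the "dense" phase $x>x_c(n)$, which contains $\tilde x_c(n)$.

### Previous results

- Duminil-Copin, Glazman, Peled and Spinka [DGPS] proved that loops are macroscopic at $x_c(n)$ for $n\in[1,2]$, with planar annulus estimates. They rely on an FKG inequality that requires $n\ge1$.
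- Crawford, Glazman, Harel and Peled [CGHP] proved, among other results, that for $n\in[1,2]$ and $x=1$ the torus carries a non-contractible loop with probability at least $1/4$.
- Glazman, Harel and Zelesko [GHZ] obtained infinitely many loops around every face for $(n,x)\in[1,2]\times[1/\sqrt2,1]$, extending [GM, GL].
- For the self-avoiding walk ($n=0$), Duminil-Copin and Smirnov [DS] identified the critical point. Recent preprints [O] treat its exponents, and also the random-cluster model with $q<1$, which is a different model.
- For $0<n<1$, Taggi [T] proved exponential decay for $x<x_c(0)+\varepsilon(n)$.

To my knowledge, long loops had not been established for any $n\in(0,1)$ at any $x$. It is remarked in [DC] that the parafermionic observable gives infinite susceptibility at $x_c(n)$. That statement concerns the weight of an added open path and does not bound the probability of a long loop.

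### New results

**Theorem 1.** Let $0<n\le1$ and $x=x_c(n)$. On every torus $G$,
$$\frac{n}{n+\sqrt{2-n}}\ \le\ \mathbb P_{G,n,x}(K\text{ is odd})\ \le\ \frac12 .$$

At $n=1$ the bounds coincide and recover a known identity for the critical Ising model [CD]. The new range is $0<n<1$.

**Corollary 2.** Let $0<n<1$, $c=n/(n+r)$ and $G=G_{L,L}$.

1. At $x=x_c(n)$, there is a non-contractible loop with probability at least $c$. Each vertex lies on a loop of length at least $2L$ with probability at least $c/L$. In particular, loop lengths do not have exponential tails uniformly in $L$.
2. The model undergoes a phase transition: the number $\inf\{x:\liminf_L\mathbb P_{G_{L,L},n,x}(K\ge1)>0\}$ lies in $[x_c(0),x_c(n)]$.

The upper bound in Theorem 1 distinguishes the dilute point from the dense one.

**Theorem 3.** Let $0<n<1$, $x=\tilde x_c(n)$ and $L\ge3$. There are $a,C>0$, depending on $n$ and $L$, such that on $G_{L,M}$, with probability at least $1-Ce^{-aM}$, the number $K$ is odd and some loop visits all $M$ rows.

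Section 7 extends Theorem 1 to the integrable $O(n)$ model on the square lattice.

All these results concern periodic boundary conditions. I do not prove the planar annulus estimates of [DGPS] for $n<1$, nor exponential decay for all $x<x_c(n)$.

### Method

For Theorem 3 we follow the strategy of Duminil-Copin [DC], which builds on Smirnov's observable [S]. Curves receive a phase proportional to their winding, tuned so that a sum over local states produces an exact cancellation. Summing over the graph gives a global identity whose signs force long curves. When the signs are wrong in a planar domain, one changes the surface. In [DC] the new surface is the universal cover of the punctured plane.

Section 3 applies this strategy on a cylinder. It proves Theorem 3, and at $x_c(n)$ it singles out the weight $-r$ for non-contractible loops. For $n<1$, however, the boundary term at $x_c(n)$ has the wrong sign.

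We therefore remove the boundary. Section 4 performs a winding-weighted edge switching of random-cluster loops, which resembles the local relation of [DC], at every edge of a torus. The result is an exact toroidal form of the Nienhuis–Baxter correspondence with colourings [N1, B]. Section 5 determines the signs in that identity, and is the main new ingredient.

## 2. Preliminaries

We use the parametrisation
$$x=\frac1{2\cos\mu},\qquad n=-2\cos4\mu,\qquad w_0=-2\cos2\mu. \tag{1}$$
The range $\mu\in(\pi/8,\pi/6]$ gives $n\in(0,1]$, $x=x_c(n)$ and $w_0=-r$. The range $\mu\in(\pi/3,3\pi/8)$ gives $n\in(0,1)$, $x=\tilde x_c(n)>1$ and $w_0=r$.

On a torus or a cylinder, define
$$Z(w)=\sum_\omega x^{|\omega|}n^{\ell(\omega)}w^{K(\omega)}.$$

We need two standard facts.

**(F1)** On a flat torus or cylinder, a simple closed curve has total turning $\pm2\pi$ if it is contractible, and $0$ otherwise.

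**(F2)** Disjoint non-contractible simple closed curves on a torus have the same primitive homology class, up to sign.

For a family of oriented closed curves on the torus, let $d\ge0$ be the greatest common divisor of the two coordinates of its total homology class, with $d=0$ for the zero class. By (F2), for $k$ disjoint non-contractible simple closed curves,
$$\sum_{\text{orientations}}\cos(\varphi d)=\sum_{\epsilon\in\{\pm1\}^k}\cos\Big(\varphi\sum_j\epsilon_j\Big)=(2\cos\varphi)^k. \tag{2}$$
This device comes from [DSZ].

## 3. The parafermionic observable on a cylinder

Cut $G_{L,M}$ along a horizontal line of $\mathbb T$ to obtain a cylinder $\mathcal C$. It has $M$ rows, each a zigzag cycle of length $2L$. Consecutive rows are joined by $L$ vertical edges, and there are $L$ half-edges at the bottom and $L$ at the top. Fix a bottom mid-edge $b$.

A *state* is a pair $(\gamma,\omega)$ such that:

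- $\gamma$ is a path that starts upwards from $b$, visits each vertex at most once, and ends at a mid-edge. The trivial path is allowed.
- $\omega$ is a loop configuration on the vertices not visited by $\gamma$.

The weight of a state is
$$x^{|\gamma|+|\omega|}\,n^{\ell(\omega)}\,w_0^{K(\omega)}\,e^{i\mu t(\gamma)},$$
where $|\gamma|$ counts vertices and $t(\gamma)$ is the number of left turns minus the number of right turns. These are the terms of Smirnov's observable of spin $1-3\mu/\pi$, multiplied by the final direction of $\gamma$.

Let $Z^\uparrow$ and $Z^\downarrow$ be the total weights, without the phase, of the states in which $\gamma$ exits at the top and at the bottom respectively.

**Proposition 4.** With the parameters (1),
$$Z_{\mathcal C}(w_0)=Z^\uparrow+\cos(3\mu)\,Z^\downarrow. \tag{3}$$

The local argument is that of [S, DS]. The weight $w_0$ also appears in Jacobsen's transfer-matrix criterion [J].

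*Proof.* Fix a vertex $v$. We claim that the states in which the end of $\gamma$ points towards $v$ have the same total weight as those in which $v$ is the last vertex of $\gamma$.

If $\gamma$ points towards $v$ and $v$ is unoccupied, then $\gamma$ has two extensions through $v$. Their combined relative weight is $x(e^{i\mu}+e^{-i\mu})=1$. Every state with last vertex $v$ arises exactly once in this way.

The states pointing towards an occupied $v$ fall into triples. A triple is determined by a path $\gamma_0$ pointing towards $v$, a cycle $D$ through $v$ disjoint from $\gamma_0$, and the remaining loops. In one member, $D$ is a loop of $\omega$. In the other two, $\gamma$ continues from $\gamma_0$ around $D$, in either direction, and stops just before returning to $v$.

Orient $D$. Let $t(D)$ be its signed number of turns and $\epsilon=\pm1$ its turn at $v$. A path entering $D$ by the third edge at $v$ makes the opposite turn there, so it accumulates $t(D)-2\epsilon$.

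- If $D$ is contractible, then $\gamma_0$ lies outside it, so $t(D)=6\epsilon$. The triple has weight proportional to $n+2\cos4\mu=0$.
- If $D$ is non-contractible, then $t(D)=0$. The triple has weight proportional to $w_0+2\cos2\mu=0$.

This proves the claim. Summing it over $v$ shows that the states with trivial path have the same total weight as the exiting states. Lifting to the universal cover of $\mathcal C$ shows that $t(\gamma)=0$ for an exit at the top and $t(\gamma)=\pm3$ for an exit at the bottom. Taking real parts gives (3). ∎

**Proof of Theorem 3.** Here $w_0=r>n$ and $\cos3\mu<0$, so (3) gives
$$Z^\uparrow\ge Z_{\mathcal C}(r). \tag{4}$$

Take $M\ge3$ and view $G_{L,M+1}$ as $\mathcal C$ with one extra row. The number of occupied vertical edges between consecutive rows has the same parity at every level. Split the torus partition function accordingly as $Z_{\rm even}+Z_{\rm odd}$. In the odd sector, (F2) implies that $K$ is odd and that some loop visits every row.

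Every state counted by $Z^\uparrow$ has $K(\omega)=0$, and its path can be closed by an arc of the extra row. This map is injective and $x>1$, so
$$Z_{\rm odd}\ge nZ^\uparrow. \tag{5}$$

In a configuration of even parity we can *clear* a row $R$ as follows. Delete all edges with an endpoint in $R$. Each neighbouring row then has an even number of vertices of odd degree. Repair these by taking the symmetric difference with suitable arcs of that row.

This operation affects a fixed set of $8L$ edges. It is therefore boundedly many-to-one, and it changes the weight by a bounded factor, with bounds depending only on $n$ and $L$. Clearing the extra row gives
$$Z_{\rm even}\le C_1Z_{\mathcal C}(n). \tag{6}$$

On $\mathcal C$, clear an inner row and then occupy its whole cycle. This shows that, under the loop $O(n)$ measure on $\mathcal C$, each inner row is a loop with probability at least some $p>0$ independent of $M$. By Jensen's inequality,
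$$Z_{\mathcal C}(r)/Z_{\mathcal C}(n)=\mathbb E_{\mathcal C}\big[(r/n)^K\big]\ge(r/n)^{p(M-2)}.$$
Together with (4)–(6), this makes $Z_{\rm even}/Z_{\rm odd}$ exponentially small in $M$. ∎

At $x_c(n)$ with $n<1$ we have $w_0<0$ and $\cos3\mu>0$, so this argument fails. We now turn to the torus identity.

## 4. Edge switching on the torus

From now on $0<n\le1$ and $x=x_c(n)$. Put
$$\theta=\frac\pi2-\mu,\qquad \delta=2\cos\theta,\qquad Q=\delta^2.$$
Then
$$x=\frac1{2\sin\theta},\qquad n=-2\cos4\theta,\qquad Q=2-r\in(0,1].$$

Let $H=(V,E)$ be a finite graph embedded in the torus. Multiple edges and self-loops are allowed, and faces need not be discs. The *rank* of a connected subgraph is the rank (0, 1 or 2) of the subgroup of $\mathbb Z^2$ generated by the homology classes of its cycles. For $A\subset E$, let $k_j(A)$ be the number of components of $(V,A)$ of rank $j$. Define
$$\Phi_H(Y)=(-1)^{|V|}\sum_{A\subset E}(-1)^{|A|}\,Q^{k_0(A)}\,Y^{k_1(A)}.$$

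Let $\Gamma=\mathbb T/\Lambda$ be the triangulation dual to $G$. It has $N$ vertices and $2N$ triangles, where $N$ is the index of $\Lambda$.

**Proposition 5.** On every torus, $Z(w)=x^{2N}\,\Phi_\Gamma(w+2)$.

*Proof.* Both sides are polynomials, so we may take $w=2\cos\varphi$. Put $\eta=2\cos(\varphi/2)$, so that $\eta^2=w+2$.

**Step 1: random-cluster loops.** Thicken $(V,A)$ to a surface $S(A)$ made of small discs around the vertices and thin bands along the edges of $A$. Its Euler characteristic is $N-|A|$. Let $c_0$ and $c_1$ count its contractible and non-contractible boundary curves.

A component of rank 0, 1 or 2 thickens respectively to a disc, a non-contractible annulus or the whole torus, in each case with some discs removed. Its Euler characteristic plus its number of contractible boundary curves is therefore 2, 0 or 0. Hence
$$N-|A|+c_0=2k_0,\qquad c_1=2k_1.$$
It follows that
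$$\Phi_\Gamma(\eta^2)=(-\delta)^N\,\Xi,\qquad\text{where}\quad \Xi=\sum_A(-1/\delta)^{|A|}\delta^{c_0}\eta^{c_1}. \tag{7}$$

**Step 2: winding phases.** Orient the boundary curves in all possible ways, as in [BKW]. Give a curve of total turning $W$ the phase $e^{i\theta W/2\pi}$, and give the whole family the factor $\cos(\varphi d/2)$. By (F1) and (2), the sum over orientations is $\delta^{c_0}\eta^{c_1}$.

Give a curve the sign $\sigma=+1$ if $S(A)$ is on its left, and $\sigma=-1$ otherwise. The curves consist of two kinds of pieces.

- Each corner of each triangle contains an arc. It turns by $\sigma\pi/3$ and has phase $e^{i\theta\sigma/6}$.
- Each edge of $A$ has two band sides. Including its two junctions, a band side turns by $-\sigma\pi$ and has phase $e^{-i\theta\sigma/2}$.

An oriented configuration is thus a set $A$ together with a sign at every corner, subject to the following rules. An edge $e$ sees an ordered pair of signs on each of its two sides, one sign at each end of $e$. If $e\notin A$, the two pairs must be equal. If $e\in A$, each pair must be constant.

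**Step 3: switching an edge.** Fix all corner signs and sum over the two states of $e$.

If one of the pairs is non-constant, only $e\notin A$ is possible. The sum is 1 if the pairs agree and 0 otherwise. When they agree, call $e$ *mixed*, and draw an arrow across it with the $+$ end on its left.

If the pairs are $(\sigma,\sigma)$ and $(\sigma',\sigma')$, the sum factorises:
$$\mathbf 1_{\sigma=\sigma'}-\delta^{-1}e^{-i\theta(\sigma+\sigma')/2}=\beta_\sigma\beta_{\sigma'},\qquad \beta_\sigma:=\delta^{-1/2}\,\sigma\, e^{i\theta\sigma/2}. \tag{8}$$
This follows from $\delta=e^{i\theta}+e^{-i\theta}$. Assign the two factors to the two triangles adjacent to $e$.

Every triangle has zero or two mixed sides, and in the second case one arrow enters and one leaves. The arrows therefore form an oriented loop configuration $\vec\omega$ on $G$.

The boundary curves cross each mixed edge twice in the direction of its arrow. They have intersection number zero with every other edge. Since the cycles of $\Gamma$ generate the homology of the torus, the total class of the boundary curves is twice that of $\vec\omega$. The global factor is thus $\cos(\varphi\, d(\vec\omega))$. It depends only on the signs, which justifies summing over the edges independently.

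**Step 4: triangles.** Given $\vec\omega$, the signs in a visited triangle are determined. In an unvisited triangle the three signs have a common value, which is free.

An unvisited triangle contributes
$$\kappa:=\sum_{\sigma=\pm1}e^{i\theta\sigma/2}\beta_\sigma^3=2i\,\delta^{-3/2}\sin2\theta=\frac{i}{x\sqrt\delta}.$$
A visited triangle with signs $\sigma,\sigma,-\sigma$ contributes
$$e^{i\theta\sigma/6}\beta_\sigma=\delta^{-1/2}\sigma e^{2i\theta\sigma/3}=\kappa\,x\,e^{i\sigma(2\theta/3-\pi/2)}.$$
The loop turns around the minority corner, so $\sigma=+1$ is a right turn and $\sigma=-1$ is a left turn.

By (F1), the phases along a contractible loop, summed over its two orientations, give $2\cos(4\theta-3\pi)=n$. The phases along a non-contractible loop cancel, and by (2) these loops contribute $w^K$ in total. Hence
$$\Xi=\kappa^{2N}Z(w)=(-x^2\delta)^{-N}Z(w).$$
Combining this with (7) proves the proposition. ∎

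## 5. The sign theorem

**Theorem 6.** Let $0\le Q\le1$ and let $H$ be a finite graph embedded in the torus.

**(a)** If $H$ is connected, then
$$\Phi_H(Q+y)=a_0+\sum_{j\ge1}a_jy^j\qquad\text{with } a_0\le0\text{ and } a_j\ge0\text{ for all } j\ge1.$$

**(b)** If $H$ has no component of rank 0, then $\Phi_H(1)\ge0$.

Part (a) is a toroidal relative of the classical fact that chromatic polynomials have constant sign on $(0,1)$. Part (b) is the analogous fact for Zaslavsky's gain graphs [Z], and we include a proof for completeness.

*Proof.* We use two identities.

First, let $e$ be an edge that is not a self-loop. Contracting it gives an embedded graph $H/e$. For sets $A\ni e$, contraction preserves the ranks of all components and lowers both $|A|$ and $|V|$ by one. Hence
$$\Phi_H=\Phi_{H-e}+\Phi_{H/e}. \tag{9}$$

Second, if $H$ has a contractible self-loop, then $\Phi_H=0$. Indeed, switching that edge changes the sign of each term and no rank.

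**Proof of (a).** The required sign pattern is preserved under addition. If $e$ is neither a self-loop nor a bridge, both graphs on the right of (9) are connected. By induction on the number of edges, we may therefore assume that $H$ is a tree $T$ with non-contractible self-loops attached.

Call the homology class of a self-loop, taken up to sign, its *direction*. Let $p$ be the number of directions that occur. Note that a leaf of $T$ carrying no self-loop contributes a factor $1-Q$ to $\Phi_H$.

*Case $p=0$.* Here $\Phi_H=-Q(1-Q)^{|V|-1}$, a non-positive constant.

*Case $p\ge2$.* By (F2), self-loops of different directions intersect, so they are attached to the same vertex. Consequently all self-loops are attached to one vertex. Remove the other vertices leaf by leaf.

For the remaining vertex, consider the sum over $A$. The empty set contributes $Q$. The non-empty sets within any one direction contribute $-Y$ in total. Since $\sum_A(-1)^{|A|}=0$, the sets of rank 2 contribute $p-1$. Thus
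$$\Phi_H(Q+y)=(1-Q)^{|V|-1}\big[py-(p-1)(1-Q)\big],$$
which has the required signs.

*Case $p=1$.* Call a vertex *marked* if it carries a self-loop. Fix $A\subset E(T)$ and sum over the self-loops. A component of $(V,A)$ without marked vertices has weight $Q$. A component with a marked vertex has weight $s:=Q-Y=-y$. Therefore
$$(-1)^{|V|}\Phi_H=\sum_{A\subset E(T)}(-1)^{|A|}\,Q^{\#\text{unmarked components}}\,s^{\#\text{marked components}}. \tag{10}$$

Temporarily take $s<Q$ to be positive integers. By inclusion–exclusion, (10) counts the proper colourings of $T$ by $\{1,\dots,Q\}$ in which marked vertices receive colours at most $s$.

Root $T$ at a marked vertex $o$, and let $m_v$ be the number of proper descendants of $v$. Let $(-1)^{m_v}f_v$ count such colourings of the subtree at $v$ in which $v$ has a prescribed colour $\le s$. Define $(-1)^{m_v}g_v$ in the same way for a prescribed colour $>s$.

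A child $u$ of $v$ contributes the factor $-[(s-1)f_u+(Q-s)g_u]$ to $f_v$. If $v$ is unmarked, it contributes $-[sf_u+(Q-s-1)g_u]$ to $g_v$. In terms of $y=-s$,
$$f_v=\prod_{u\text{ child of }v}\big[(1+y)(f_u-g_u)+(1-Q)g_u\big],$$
$$g_v=\mathbf 1_{\{v\text{ unmarked}\}}\prod_{u\text{ child of }v}\big[y(f_u-g_u)+(1-Q)g_u\big].$$
The root has $s$ possible colours, so $\Phi_H(Q+y)=y f_o$. The recursions define polynomials in $(Q,y)$, so this identity extends from integers to all values of $Q$ and $y$.

Now return to $0\le Q\le1$. We claim that $g_v$ and $f_v-g_v$ have non-negative coefficients as polynomials in $y$. Suppose this holds for all children $u$ of $v$, which is vacuous at a leaf. Then every bracket above has non-negative coefficients. Each bracket in $f_v$ exceeds the corresponding bracket in $g_v$ by $f_u-g_u$, so $f_v$ dominates $g_v$ coefficientwise. This proves the claim.

Hence $yf_o$ has zero constant term and non-negative coefficients, which completes (a).

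**Proof of (b).** We induct on the number of edges. If all edges are self-loops, then $\Phi_H(1)$ is a product over vertices, and each factor is $0$ or $1-Q$.

Otherwise, choose an edge $e$ that is not a self-loop. The graph $H/e$ has no component of rank 0. If the same holds for $H-e$, we conclude by (9).

Suppose instead that $H-e$ has a component $D$ of rank 0. It contains an end of $e$. We claim that
$$k_0(A)=k_0(A\cup\{e\})+1\qquad\text{for all }A\subset E\setminus\{e\}.$$

If $e$ joins two components of $(V,A)$, then one of them lies in $D$ and has rank 0. The merged component has the rank of the other, so the claim holds.

If both ends of $e$ lie in one component of $(V,A)$, that component lies in $D$. Then $D+e$ is a component of $H$, so it contains a non-contractible cycle, which must pass through $e$. Since $D$ has rank 0, all paths in $D$ between the ends of $e$ are homotopic. So every cycle of $D+e$ through $e$ is non-contractible, and the claim holds again.

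The claim gives $\Phi_{H-e}(1)=-Q\,\Phi_{H/e}(1)$. By (9),
$$\Phi_H(1)=(1-Q)\,\Phi_{H/e}(1)\ge0.\qquad∎$$

## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** The graph $\Gamma$ is connected and has rank 2, and $w+2-Q=w+r$. Proposition 5 and Theorem 6 therefore give
$$Z(w)=z_0+\sum_{j\ge1}z_j(w+r)^j,\qquad z_0\le0,\quad z_j\ge0\ \ (j\ge1),\qquad Z(-1)\ge0. \tag{11}$$
In particular, $Z$ is convex and non-decreasing on $[-r,\infty)$, and $Z(-r)\le0$.

Since $n\le1$, we have $-r\le-1\le-n<n$. Monotonicity gives
$$Z(-n)\ge Z(-1)\ge0.$$
Convexity on $[-r,n]$ gives
$$Z(-n)\le\frac{2n}{r+n}\,Z(-r)+\frac{r-n}{r+n}\,Z(n)\le\frac{r-n}{r+n}\,Z(n).$$
Therefore
$$\mathbb P(K\text{ odd})=\frac12\Big(1-\frac{Z(-n)}{Z(n)}\Big)\in\Big[\frac n{n+r},\ \frac12\Big].\qquad∎$$

*Example.* For the three-face torus whose graph is $K_{3,3}$, direct enumeration gives $Z(w)=1+3nx^6+w(9x^4+3x^6)$. Substituting $x^{-2}=2+r$ and $n=2-r^2$ yields
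$$x^{-6}Z(-r)=(r-1)(r-7)(r+2),\qquad x^{-6}Z(-1)=(r-1)(r^2+4r+7).$$
For $1\le r<\sqrt2$, these have the signs stated in (11).

**Proof of Corollary 2.** A non-contractible loop of $G_{L,L}$ has at least $2L$ vertices, because two steps in $\mathbb H$ produce a displacement of one step in $\mathbb T$. The graph $G_{L,L}$ is vertex-transitive and has $2L^2$ vertices. Part 1 now follows from Theorem 1, as does the upper bound in part 2.

For the lower bound, deleting a prescribed cycle of length $k$ shows that it belongs to $\omega$ with probability at most $nx^k$. By [DS], the number of self-avoiding walks of length $k$ from a vertex of $\mathbb H$ is $x_c(0)^{-k}e^{o(k)}$. A self-avoiding walk on the torus lifts to one on $\mathbb H$. So for $x<x_c(0)$, a union bound over cycles of length at least $2L$ gives $\mathbb P(K\ge1)\to0$. ∎

## 7. The square lattice

Keep $\mu\in(\pi/8,\pi/6]$ and $n=-2\cos4\mu$, and set
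$$\alpha=\frac{\sin(\mu/2)}{\sin(3\mu/2)}=\frac1{1+2\cos\mu},\qquad \rho_0=1+2\cos2\mu+2\alpha,\qquad \rho_1=\frac{\sin2\mu}{\sin(3\mu/2)}.$$
On a square-lattice torus $\mathbb Z^2/\Lambda$, draw disjoint loops through midpoints of edges. Each face is of one of four types:

- empty, with weight $\rho_0$;
- containing one quarter-circle, with weight $\rho_1$;
- containing one straight segment, with weight $1$;
- containing two quarter-circles around opposite corners, with weight $\alpha$.

Each loop has weight $n$. These are the isotropic integrable weights of [N2], for which the parafermionic relation holds [IC].

**Theorem 7.** The bounds of Theorem 1 hold for this model on every torus.

*Proof.* Note that $\alpha<1/2$. Form a random embedded graph $H$ from $\mathbb Z^2/\Lambda$ as follows. Independently in each face, add the first diagonal with probability $\alpha$, the second with probability $\alpha$, and neither with probability $1-2\alpha$. Let $Z_\square(w)$ be the partition function of the loop model with weight $w$ for non-contractible loops. We claim that
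$$Z_\square(w)=\mathbb E\,\Phi_H(w+2). \tag{12}$$
Theorem 6 then gives (11) for $Z_\square$, and the proof of Theorem 1 applies unchanged.

Formula (7) holds for every embedded graph. Averaging it over $H$ gives a sum over sets $A$ with at most one diagonal per face, with an extra factor $\alpha$ for each diagonal. The square lattice has equally many vertices and faces, so we assign one factor $-\delta$ to each face.

Apply Steps 2 and 3 of Proposition 5 to the horizontal and vertical edges. A corner of angle $\psi$ now has phase $e^{i\theta\sigma\psi/2\pi}$. This gives a sum over arrow configurations of $\cos(\varphi d)$ times a product of face weights.

Write $\tau=+1$ for a right turn and $\tau=-1$ for a left turn. A diagonal belonging to $A$ splits its face into two halves. A half without arrows contributes $\beta_+^2+\beta_-^2=1$. A half whose arrows make a turn $\tau$ contributes $e^{-i\theta\tau/2}$.

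In the loop model, orient the loops and give each quarter-circle the phase $\zeta^\tau$, where $\zeta=e^{i(\theta-3\pi/4)}$. Since $\zeta^4+\zeta^{-4}=n$, (F1) and (2) express $Z_\square(w)$ as a sum of the same form. The face weights are as follows.

| Arrows on the face | No diagonal in $A$ | A diagonal in $A$ | Loop model |
|---|---|---|---|
| none | $3-Q$ | $2\alpha$ | $\rho_0$ |
| one turn $\tau$ | $-e^{3i\theta\tau/2}$ | $\alpha e^{-i\theta\tau/2}$ | $\rho_1\zeta^\tau$ |
| straight | $1$ | $0$ | $1$ |
| in, in, out, out | $0$ | $\alpha$ | $\alpha$ |
| in, out, in, out | $-\delta$ | $\alpha\delta$ | $\alpha(\zeta^2+\zeta^{-2})$ |

In each row, the two middle entries add up to the last one.

- The first row follows from $Q=2-2\cos2\mu$.
- The second, after division by $\zeta^\tau$, reads $e^{-i\tau\mu/2}+\alpha e^{3i\tau\mu/2}=\rho_1$.
- The fifth follows from $\zeta^2+\zeta^{-2}=-2\delta\cos\mu$ and $1-\alpha=2\alpha\cos\mu$.

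This proves (12). ∎

## References

[B] R. J. Baxter, *q colourings of the triangular lattice*, J. Phys. A 19 (1986).

[BKW] R. J. Baxter, S. B. Kelland, F. Y. Wu, *Equivalence of the Potts model or Whitney polynomial with an ice-type model*, J. Phys. A 9 (1976).

[CD] D. Cimasoni, H. Duminil-Copin, *The critical temperature for the Ising model on planar doubly periodic graphs*, Electron. J. Probab. 18 (2013).

[CGHP] N. Crawford, A. Glazman, M. Harel, R. Peled, *Macroscopic loops in the loop O(n) model via the XOR trick*, arXiv:2001.11977.

[DC] H. Duminil-Copin, *Divergence of the correlation length for critical planar FK percolation with 1 ≤ q ≤ 4 via parafermionic observables*, arXiv:1208.3787.

[DGPS] H. Duminil-Copin, A. Glazman, R. Peled, Y. Spinka, *Macroscopic loops in the loop O(n) model at Nienhuis' critical point*, J. Eur. Math. Soc. 23 (2021), 315–347.

[DS] H. Duminil-Copin, S. Smirnov, *The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$*, Ann. of Math. 175 (2012), 1653–1665.

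[DSZ] P. Di Francesco, H. Saleur, J.-B. Zuber, *Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models*, J. Stat. Phys. 49 (1987).

[GHZ] A. Glazman, M. Harel, N. Zelesko, *Planar percolation and the loop O(n) model*, arXiv:2508.20917.

[GL] A. Glazman, P. Lammers, *Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models*, Comm. Math. Phys. (2025).

[GM] A. Glazman, I. Manolescu, *Uniform Lipschitz functions on the triangular lattice have logarithmic variations*, Comm. Math. Phys. 381 (2021).

[IC] Y. Ikhlef, J. Cardy, *Discretely holomorphic parafermions and integrable loop models*, J. Phys. A 42 (2009).

[J] J. L. Jacobsen, *Critical points of Potts and O(N) models from eigenvalue identities in periodic Temperley–Lieb algebras*, arXiv:1507.03027.

[N1] B. Nienhuis, *Exact critical point and critical exponents of O(n) models in two dimensions*, Phys. Rev. Lett. 49 (1982).

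[N2] B. Nienhuis, *Critical and multicritical O(n) models*, Physica A 163 (1990).

[O] OpenAI, *Mass and covering exponents for fixed-length honeycomb walks* and *Self-dual random-cluster interfaces below one*, preprints (2026), github.com/openai/math.

[S] S. Smirnov, *Discrete complex analysis and probability*, Proc. ICM 2010.

[T] L. Taggi, *Shifted critical threshold in the loop O(n) model at arbitrarily small n*, Electron. Commun. Probab. 23 (2018).

[Z] T. Zaslavsky, *Biased graphs III: chromatic and dichromatic invariants*, J. Combin. Theory Ser. B 64 (1995).
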